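\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amssymb,amsthm,hyperref}

\newcommand{\B}{\mathbb{B}}
\newcommand{\PB}{\mathbb{PB}}
\newcommand{\EB}{\widehat{\mathbb{B}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sT}{\mathsf{T}}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\QI}{QI}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}{Question}
\newtheorem*{convention}{Convention}
\newtheorem*{observation}{Observation}

\begin{document}
\title[Q.I. rigidity of graph braid groups]{Quasi-isometric rigidity of braid groups over $2$-connected graphs and its applications}
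\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An and Oh classified, up to quasi-isometry, the $2$-braid groups over graphs of circumference at most one and the $4$-braid groups over trees. We treat every $2$-connected graph $\Gamma$ and every number $n\ge6$ of strands, and prove that each quasi-isometry of $\B_n(\Gamma)$ is at bounded distance from a map induced by an automorphism of $\Gamma$. Consequently, every finitely generated group quasi-isometric to $\B_n(\Gamma)$ is virtually isomorphic to it, and its quasi-isometry type determines $\Gamma$ and $n$ among all graph braid groups on at least six strands. We also compute the automorphism group and the abstract commensurator of $\B_n(\Gamma)$, and show that this rigidity fails whenever the graph has a cut point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
How much of a finitely generated group can be recovered from its large scale geometry? The strongest answer one can hope for is that the group has finite index in its own quasi-isometry group. This holds for mapping class groups, apart from a few small cases \cite{Ham05,BKMM12,Bow18}. Right-angled Artin groups (RAAGs) are far more flexible, even when their outer automorphism groups are finite \cite{BKS08,HK18}.

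We ask this question for \emph{graph braid groups}. For a finite connected graph $\Gamma$, the groups $\B_n(\Gamma)$ and $\PB_n(\Gamma)$ are the fundamental groups of the spaces of unordered and ordered configurations of $n$ distinct points in $\Gamma$. They act geometrically on $\CAT(0)$ cube complexes \cite{Abr00,Swi01} and embed into RAAGs \cite{CW04}, and much of their study has been guided by the comparison with RAAGs; see \cite{KKP12}.

On the geometric side, Genevois \cite{Gen21} decided which of these groups are hyperbolic, toral relatively hyperbolic or acylindrically hyperbolic. The intersection complex of Fernandes \cite{Fer12} and Oh \cite{Oh22} is a quasi-isometry invariant in dimension two. An and Oh \cite{AO25} used it to classify the $2$-braid groups over graphs of circumference at most one and the $4$-braid groups over trees. There, infinitely many graphs may give the same quasi-isometry type. More recently, An and Oh \cite{AO26} found all graph braid groups quasi-isometric to free groups, and An, Oh and Park \cite{AOP26} described a hierarchically hyperbolic structure for any number of strands. As far as we know, no infinite graph braid group was known to have finite index in its quasi-isometry group.

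We show that, from six strands on, the flexibility found in \cite{AO25} requires a cut point. Without one, graph braid groups are as rigid as mapping class groups.

\subsection{\texorpdfstring{$2$}{2}-connected graphs and their braid groups}
All graphs are finite and connected. A vertex is \emph{essential} if its valency is at least three. We call $\Gamma$ \emph{$2$-connected} if it has an essential vertex and no point of $\Gamma$ separates it. We suppress bivalent vertices, so multiple edges are allowed and $\Aut(\Gamma)$ is the finite group of isotopy classes of homeomorphisms of $\Gamma$. No planarity or other assumption is made.

Let $X_n(\Gamma)$ be the universal cover of \'Swi\k{a}tkowski's cubical model for the configuration space (Section~\ref{sec:model}). A graph isomorphism $\Gamma\to\Lambda$ induces an isomorphism of the models, whose lifts $X_n(\Gamma)\to X_n(\Lambda)$ we call \emph{geometric isomorphisms}. The geometric automorphisms of $X_n(\Gamma)$ form the \emph{extended braid group}, which fits into an exact sequence
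\[
1\longrightarrow\B_n(\Gamma)\longrightarrow\EB_n(\Gamma)\longrightarrow\Aut(\Gamma)\longrightarrow1 .
\]

\begin{maintheorem}[Theorem~\ref{thm:rigidity}]\label{main:rigidity}
Let $\Gamma$ and $\Lambda$ be $2$-connected graphs and let $n,m\ge6$. If $f:X_n(\Gamma)\to X_m(\Lambda)$ is a quasi-isometry, then $n=m$ and $f$ is at bounded distance from a unique geometric isomorphism. The bound depends on $f$ only through its quasi-isometry constants.
\end{maintheorem}

The proof has two parts.

\subsubsection{The poset of factors}
Divide $\Gamma$ into two connected parts and distribute the particles between them. The two sets of particles move independently, and this gives a product region $F\times F^\perp$ in $X_n(\Gamma)$. We show that quasi-isometries preserve the regions in which both factors branch, and hence preserve a poset $\cF$ of factors (Theorem~\ref{thm:poset}). This poset replaces the intersection complex.

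These regions need not contain flats of maximal dimension, which are the starting point of the quasiflat theorems in \cite{Hua17,BHS21,BBP26}. We use instead $2$-dimensional flats spanned by a generic direction in each factor. This is what makes the bound on $n$ independent of $\Gamma$.

\subsubsection{Recovering the cube complex}
The second part plays the role of Ivanov's theorem on the curve complex \cite{Iva97}. The motions of $k$ particles through one vertex $v$ form a tree, which we call a \emph{$k$-tree}. We first show that $2$-trees and $3$-trees are preserved (Proposition~\ref{prop:recognize}). A hexagon of $2$-trees and $3$-trees in $\cF$ then singles out a position in which $v$ is occupied. From these hexagons we rebuild the hyperplanes, the cube complex, and finally the graph.

\subsection{Applications}
The first application describes all groups with the large scale geometry of $\B_n(\Gamma)$.

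\begin{maintheorem}[Theorem~\ref{thm:groups}]\label{main:groups}
Let $\Gamma$ be $2$-connected and $n\ge6$.
\begin{enumerate}
\item Every finitely generated group quasi-isometric to $\B_n(\Gamma)$ maps to $\EB_n(\Gamma)$ with finite kernel and finite index image.
\item For any graph $\Lambda$ and any $m\ge6$, the group $\B_m(\Lambda)$ is quasi-isometric to $\B_n(\Gamma)$ if and only if $m=n$ and $\Lambda$ is homeomorphic to $\Gamma$.
\end{enumerate}
\end{maintheorem}

The second is algebraic.

\begin{maintheorem}[Theorem~\ref{thm:aut}]\label{main:aut}
Let $\Gamma$ be $2$-connected and $n\ge6$. Then
\[
\Aut(\B_n(\Gamma))\cong\Comm(\B_n(\Gamma))\cong\QI(\B_n(\Gamma))\cong\EB_n(\Gamma).
\]
Moreover, $\Out(\B_n(\Gamma))\cong\Aut(\Gamma)$ and $\Out(\PB_n(\Gamma))\cong\mathbb{S}_n\times\Aut(\Gamma)$.
\end{maintheorem}

Finally, the hypothesis on the graph cannot be weakened.

\begin{maintheorem}[Theorem~\ref{thm:sharp}]\label{main:sharp}
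Let $\Gamma$ be a graph with an essential vertex and let $n\ge6$. The following are equivalent: $\Gamma$ is $2$-connected; $\B_n(\Gamma)$ has finite index in $\QI(\B_n(\Gamma))$; $\Out(\B_n(\Gamma))$ is finite.
\end{maintheorem}

\subsection{Remarks and questions}
\begin{enumerate}
\item Several ideas are borrowed. Our labels are a variant of the colorings in \cite{CW04,Gen21}, and our factors are close to the legal-pair lifts of \cite{AOP26}. Linked planes are a homotopical form of the full support property of Morse quasiflats, due to Huang, Kleiner and Stadler \cite{HKS22}. Cubulating a plane in an asymptotic cone and straightening it by branching is Bowditch's method in top rank \cite{Bow18}; see also \cite{BBP26}. The use of parallel trees follows \cite{KKL98}, and the return from cones to the space follows \cite{KL97}.

\item Some bound on $n$ is needed. For instance, $\B_2(K_5)$ is a surface group \cite{Abr00} and $\B_3(K_{2,3})$ is free \cite{AO26}. We do not treat $n=4,5$.
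\begin{question}
For which $2$-connected graphs does Main Theorem~\ref{main:rigidity} hold with four or five strands?
\end{question}

\item Main Theorem~\ref{main:groups} does not compare two graphs which both have cut points.
\begin{question}
For an arbitrary graph $\Gamma$ and large $n$, does the quasi-isometry type of $\B_n(\Gamma)$ determine the maximal $2$-connected subgraphs of $\Gamma$?
\end{question}
\end{enumerate}

\subsection{Organization of the paper}
Section~\ref{sec:prelim} recalls median geometry and the cubical model. Factors are introduced in Section~\ref{sec:factors}, and their quasi-isometry invariance is proved in Section~\ref{sec:invariance}. Section~\ref{sec:trees} studies $k$-trees. We prove Main Theorem~\ref{main:rigidity} in Section~\ref{sec:rigidity} and the other main theorems in Section~\ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Cube complexes and their asymptotic cones}
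We use the combinatorial metric on a finite dimensional $\CAT(0)$ cube complex $X$, and the following standard facts; see \cite[Section~2]{BHS17}. Finitely many pairwise intersecting convex subcomplexes have a common vertex (the \emph{Helly property}). For convex subcomplexes $C$ and $C'$, the image of $C'$ under the nearest point projection $\pi_C$ is the \emph{gate} of $C'$ in $C$. It is convex, and it is crossed by exactly the hyperplanes that cross both $C$ and $C'$. Convex subcomplexes crossed by the same hyperplanes are \emph{parallel}. The parallel copies of $C$ span a convex product $C\times C^\perp$, the \emph{parallel set} of $C$.

Fix a non-principal ultrafilter $\omega$; the words `limit' and `almost all' refer to it. An asymptotic cone $M$ of $X$ is a complete geodesic median metric space. We write $\mu$ for the median and $[p,q]=\{z\mid d(p,z)+d(z,q)=d(p,q)\}$. A subset is \emph{convex} if it contains the interval between any two of its points. Limits of convex subcomplexes are closed and convex. Intervals, nearest point projections and convex hulls of triples commute with limits. The $\CAT(0)$ metric of $X$ induces a bilipschitz equivalent $\CAT(0)$ metric on $M$. Hence $M$ is contractible, and so are its closed convex subsets, which are retracts.

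We need four facts about such spaces; see \cite{CDH10,Bow16,Bow18}.
\begin{enumerate}
\item[(M1)] Points $p,q,s,r$, in this cyclic order, form a \emph{rectangle} if each lies in the interval between its two neighbors. Then $[p,s]=[p,q]\times[p,r]$. We say that $[p,q]$ and $[p,r]$ \emph{span a rectangle} and that $[r,s]$ is \emph{parallel} to $[p,q]$. Three intervals issuing from $p$ which pairwise span rectangles span a convex product of three intervals.
\item[(M2)] For closed convex sets $C,C'$ and $z\in C$, we have $d(z,C')=d(z,\pi_C(C'))+d(C,C')$. The map $\pi_{C'}:\pi_C(C')\to\pi_{C'}(C)$ is an isometry taking each interval to a parallel one.
\item[(M3)] If convex arcs $[a,p]$ and $[p,b]$ meet only in $p$, then their union is convex unless two non-degenerate subarcs at $p$ span a rectangle. Indeed, $p\in[a,b]$, and for $z\in[a,b]$ the points $p,\mu(a,p,z),z,\mu(p,b,z)$ form a rectangle.
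\item[(M4)] A \emph{square} in $M$ is a product $I\times J$ of non-degenerate geodesics along two adjacent sides of a rectangle. Every finite subset of $M$ lies in the vertex set of a finite $\CAT(0)$ cube complex $\Upsilon$ embedded in $M$, whose $2$-cells are squares and whose combinatorial geodesics are geodesics of $M$.
\end{enumerate}
To obtain (M4), take as vertex set the finite median subalgebra generated by the subset. For each hyperplane, choose a geodesic joining the ends of one dual edge and transport it to the other dual edges by projection. Then fill in each cube as a product. The projections to the chosen intervals recover the cubical coordinates, so the result is embedded.

\subsection{A cubical model for configuration spaces}\label{sec:model}
Let $\Gamma$ be a graph without bivalent vertices whose set $V$ of essential vertices is non-empty. A \emph{placement} of the particles $[n]=\{1,\dots,n\}$ puts each particle on an essential vertex or on an edge, with at most one on each vertex, and records the order of the particles along each edge. A \emph{move} takes a particle $i$ from $v\in V$ onto an incident half-edge, where it becomes the particle nearest to $v$, or does the reverse. Its \emph{label} is $(v,i)$. Two labels are \emph{independent} if they differ in both coordinates.

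The cube complex $K_n(\Gamma)$ has placements as vertices and moves as edges. A set of moves available at a placement spans a cube exactly when the labels are pairwise independent, so $K_n(\Gamma)$ is non-positively curved. It is connected and is an $\mathbb{S}_n$-equivariant deformation retract of the ordered configuration space; see \cite{Swi01} and \cite[Theorem~2.3]{Lut14}. Thus $K_n(\Gamma)$ and $UK_n(\Gamma)=K_n(\Gamma)/\mathbb{S}_n$ have fundamental groups $\PB_n(\Gamma)$ and $\B_n(\Gamma)$. Their universal cover is $X=X_n(\Gamma)$, and we call its vertices \emph{states}.

Each hyperplane of $X$ has a label, and crossing hyperplanes have independent labels. For a set $S$ of labels, let $X_S(x)$ be the subcomplex spanned by the states reached from $x$ by moves with labels in $S$. Let $S^\perp$ be the set of labels independent of all labels in $S$. We call $S$ \emph{connected} if it is not the union of two non-empty mutually independent sets.

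\begin{lemma}\label{lem:labels}
Each $X_S(x)$ is convex, and $X_S(x)\cap X_{S'}(x)=X_{S\cap S'}(x)$. Let $C\ni x$ be a convex subcomplex and $S$ the set of labels occurring in it. Then the parallel set of $C$ is $C\times X_{S^\perp}(x)$, and $C$ is a product of convex subcomplexes with connected, mutually independent label sets.
\end{lemma}
\begin{proof}
A geodesic crosses only hyperplanes which are crossed by every path with the same endpoints. This gives the first sentence. Adjacent moves with independent labels span a square, so $X_{S\cup S'}(x)=X_S(x)\times X_{S'}(x)$ whenever $S'\subset S^\perp$. The rest follows, since a hyperplane separating two parallel copies of $C$ crosses every hyperplane of $C$, and a convex subcomplex of a product is a product.
\end{proof}

\begin{convention}
In Sections~\ref{sec:factors}--\ref{sec:rigidity}, the graphs $\Gamma$ and $\Lambda$ are $2$-connected, $n,m\ge6$, $X=X_n(\Gamma)$ and $X'=X_m(\Lambda)$. In particular, the graphs have no loops and all their vertices are essential. Constants may depend on $\Gamma,\Lambda,n,m$.
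\end{convention}

\section{Factors and product regions}\label{sec:factors}
A non-empty set $A\subset V$ is \emph{connected} if its induced subgraph is. Let $\Gamma[A]$ consist of $A$ and all edges meeting $A$, where an edge with only one end in $A$ is regarded as a pendant edge. For $P\subset[n]$, the pair $(A,P)$ is \emph{admissible} at a state $x$ if one can cut each edge between $A$ and $A^c$ so that $P$ is the set of particles on the side of $A$.

Suppose that $(A,P)$ is admissible at $x$ and $A$ is connected. Then $X_{A\times P}(x)$ is the universal cover of $K_{|P|}(\Gamma[A])$. In particular, it is cocompact, and \emph{the particles of $P$ can be brought to any placement in $\Gamma[A]$ without leaving it}. We use this freely.

\begin{definition}[Factors]
Let $(A,P)$ be admissible at $x$, with $A$ connected. Assume that $|P|\ge2$, or that $|P|=1$ and every vertex of the subgraph induced by $A$ has valency at least two. Then $F=X_{A\times P}(x)$ is a \emph{factor}, with \emph{support} $A_F\times P_F=A\times P$ and \emph{type} $(A,|P|)$. We put
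\[
F^\perp=X_{A^c\times P^c}(x),\qquad R(F)=F\times F^\perp,
\]
and call $R(F)$ the \emph{region} of $F$. The parallel copies $F(y)=X_{A\times P}(y)$, $y\in R(F)$, are regarded as the same factor. A factor quasi-isometric to $\mathbb{R}$ is a \emph{line}. We call $F$ \emph{big} if $F^\perp$ is also a factor and neither of the two is a line.
\end{definition}

The \emph{core} of a finite graph is the union of its immersed loops. If $A$ is connected and $|P|=1$, then $X_{A\times P}(x)$ is the universal cover of $\Gamma[A]$. So it is either uniformly bounded or uniformly Hausdorff close to a factor with support $A^\circ\times P$, where $A^\circ$ is the vertex set of the core of $\Gamma[A]$.

\subsection{Full geodesics}
A path in a factor is \emph{$\ell$-full} if each subpath of length $\ell$ carries every label of the support.

\begin{lemma}\label{lem:full}
There is a constant $\ell$ such that the following hold for every factor $F$ and every state $x\in F$.
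\begin{enumerate}
\item An $\ell$-full geodesic ray of $F$ starts within distance $\ell$ of $x$.
\item If $F$ is not a line, then $x$ is within distance $\ell$ of an isometrically embedded subtree of $F$ whose geodesics are $\ell$-full, and which is an infinite rooted binary tree with each edge subdivided into at most $\ell$ edges.
\item If $F$ is a line, then either $|P_F|=1$, or $|A_F|=1$ and $|P_F|=2$.
\end{enumerate}
\end{lemma}
\begin{proof}
By cocompactness, it suffices to find one ray or tree for each support $A\times P$.

Suppose that $|A|=1$ or $|P|=1$. Then $K_{|P|}(\Gamma[A])$ is a graph, and its core carries every label. For $|P|=1$ this is the definition of a factor. For $|A|=1$ it holds because the core is non-empty and invariant under permutations of $P$. If the core is a circle, then $F$ is a line and a lift of the core gives (1). This does not happen for $|P|\ge3$, because $\B_{|P|}(\Gamma[A])$ is then a free group surjecting onto a non-abelian symmetric group. If the core is not a circle, every reduced path in it can be prolonged, by a bounded amount, so as to run through all its edges and end at a vertex of valency at least three. Branching there and repeating gives (2).

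Suppose that $|A|,|P|\ge2$. For an edge $e$ with both ends in $A$, call a state of $F$ an \emph{$e$-state} if all particles of $P$ lie on $e$. Let $e,e'$ be such edges at $v$, possibly equal, and let $y$ be an $e$-state. The tree $X_{\{v\}\times P}(y)$ contains a full ray, and its $e'$-states form a coarsely dense set of leaves. Choose two $e'$-states near widely spaced points of the ray. Together with the leaf $y$, they span a tripod of bounded size in which every path between two leaves moves every particle of $P$.

Now follow a periodic walk in the subgraph induced by $A$ which visits every vertex. At each step attach such a tripod to every new leaf. In the resulting abstract binary tree, a path is a concatenation of pieces lying in tripods. Consecutive pieces use different vertices of $\Gamma$, and every piece but the first and the last moves every particle of $P$. Every sufficiently long path covers a whole period of the walk, and so carries all labels.

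It remains to see that such a path is geodesic in $X$. Otherwise it has two edges dual to one hyperplane $h$, with no hyperplane repeated between them. The hyperplanes in between all cross $h$, so their labels are independent of that of $h$. The two edges lie neither in the same piece nor in consecutive pieces. Hence a whole piece lies between them, and it moves the particle of $h$, a contradiction.
\end{proof}

\subsection{Inclusions, gates and products}
Write $F\le G$ if every hyperplane crossing $F$ crosses $G$. By Lemma~\ref{lem:full}, every label of the support occurs in $F$. So $R(F)$ is the parallel set of $F$, and we obtain the following.

\begin{lemma}\label{lem:order}
We have $F\le G$ if and only if the support of $F$ is contained in that of $G$ and $R(F)\cap R(G)\ne\varnothing$. If moreover the supports are equal, then $F=G$.
\end{lemma}
\begin{proof}
If $F\le G$, then the gate of $F$ in $G$ is a parallel copy of $F$, and so lies in both regions. Conversely, $F(y)\subset G(y)$ at a common state $y$ of the regions, with equality if the supports agree.
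\end{proof}

\begin{lemma}\label{lem:gate}
For factors $F$ and $G$, the gate of $G$ in $F$ has the form $X_{A\times P}(x)$ with $A\subset A_F\cap A_G$ and $P\subset P_F\cap P_G$. It is bounded or at finite Hausdorff distance from a product of factors.
\end{lemma}
\begin{proof}
Let $x\in F$ and $x'\in G$ realize the distance between the chosen copies, and let $A_0$ and $P_0$ be the sets of vertices and particles in the labels of a geodesic $\gamma$ from $x$ to $x'$. Put $A=(A_F\cap A_G)\setminus A_0$ and $P=(P_F\cap P_G)\setminus P_0$. A hyperplane crossing both $F$ and $G$ crosses every hyperplane of $\gamma$, so its label lies in $A\times P$. Conversely, $X_{A\times P}(x)\subset F$ is parallel along $\gamma$ to $X_{A\times P}(x')\subset G$. This identifies the gate.

A particle which at $x$ lies in the subgraph induced by $A$ does not move along $\gamma$. By admissibility at $x$ and $x'$, it belongs to $P$. For a component $A_j$ of $A$, let $P_j$ consist of the particles in the subgraph induced by $A_j$, together with the maximal initial run of particles of $P$ on each edge leaving $A_j$. The pairs $(A_j,P_j)$ are admissible at $x$, and the $P_j$ are disjoint. The gate is $\prod_jX_{A_j\times P_j}(x)$, and each term is bounded or Hausdorff close to a factor.
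\end{proof}

\begin{lemma}\label{lem:enlarge}
Let $C_1,C_2$ be convex subcomplexes through $x$, of sufficiently large diameter, with connected and mutually independent label sets. Then there are a factor $F$, with $F^\perp$ also a factor, and a state $y\in R(F)$ uniformly close to $x$, such that $C_1$ and $C_2$ lie in uniform neighborhoods of $F(y)$ and $F^\perp(y)$.
\end{lemma}
\begin{proof}
Let $A_j$ and $P_j$ be the sets of vertices and particles in the labels of $C_j$. The vertices visited by one particle form a connected set, so $A_j$ is connected. Let $A^c$ be the component of $V\setminus A_1$ containing $A_2$. Its complement $A$ is connected too.

Each particle of $P_j$ reaches $A_j$ by moves in $C_j$, and these moves fix the particles of $P_{3-j}$. So at $x$ the particles of $P_1$ lie in $\Gamma[A]$ and those of $P_2$ lie in $\Gamma[A^c]$, and on an edge between $A$ and $A^c$ the former are nearer to $A$ than the latter. Hence $(A,P)$ is admissible at $x$ for some $P$ with $P_1\subset P$ and $P_2\subset P^c$.

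If $|P|,|P^c|\ge2$, we are done. Otherwise, say $|P|=1$. Since $C_1$ is large, $\Gamma[A]$ has a non-empty core. Move the particle into it and replace $A$ by $A^\circ$. Each component of $A\setminus A^\circ$ contains a leaf of the subgraph induced by $A$, and this leaf has a neighbor in $A^c$. So $V\setminus A^\circ$ is connected, as required.
\end{proof}

\begin{definition}[The poset of factors]
The poset $\cF(X)$ consists of the big factors, together with the lines at finite Hausdorff distance from the gate of one big factor in another. It is ordered by $\le$.
\end{definition}

\section{Quasi-isometry invariance of the poset of factors}\label{sec:invariance}
This section is devoted to the following theorem.

\begin{theorem}\label{thm:poset}
A $(\lambda,\varepsilon)$-quasi-isometry $f:X\to X'$ induces an isomorphism of posets $f_*:\cF(X)\to\cF(X')$, which restricts to a bijection between the big factors. There is $D_0=D_0(\lambda,\varepsilon)$ such that, for every big factor $F$, we have $f_*(F^\perp)=(f_*F)^\perp$ and $f(R(F))$ lies in the $D_0$-neighborhood of $R(f_*F)$.
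\end{theorem}

\subsection{Limit regions}
Let $M$ and $M'$ be asymptotic cones of $X$ and $X'$, with arbitrary base points and scaling constants $s_i\to\infty$. A \emph{limit region} in $M$ is a non-empty limit $E\times E^\perp$ of regions $F_i\times F_i^\perp$ of big factors. Its subsets $E\times\{y\}$ and $\{x\}\times E^\perp$ are the \emph{horizontal} and \emph{vertical slices}.

A \emph{full tree} in $E$, or in $E^\perp$, is a limit of trees given by Lemma~\ref{lem:full}(2). Every point of $E$ or $E^\perp$ lies in one. A full tree is a complete $\mathbb{R}$-tree in which every point is the center of a tripod of rays. In particular, each of its arcs extends to a geodesic line.

\begin{lemma}\label{lem:constant}
Let $I$ be a non-degenerate arc or a geodesic line in a full tree of $E$, placed in any horizontal slice. Then $I$ is convex, and $\pi_I$ is locally constant on $M\setminus(I\times E^\perp)$. In particular, if $I$ is an arc, every interval parallel to it has the form $I\times\{y\}$ with $y\in E^\perp$.
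\end{lemma}
\begin{proof}
It suffices to treat an arc, which is a limit of $\ell$-full geodesics $\gamma_i\subset F_i$. Let $h_1,h_2,\dots$ be the hyperplanes of $\gamma_i$ in order. If $k>j+\ell$, some hyperplane between $h_j$ and $h_k$ has the vertex of one and the particle of the other. It crosses neither, so it separates them. It follows that the interval $C_i$ between the ends of $\gamma_i$ lies within distance $\ell$ of $\gamma_i$. Hence $I=\lim C_i$ is convex.

Suppose that $\pi_I(z)\ne\pi_I(z')$, and represent $z,z'$ by states $z_i,z_i'$. For almost all $i$, there is $j$ such that $h_{j-2\ell},\dots,h_{j+2\ell}$ all separate $z_i$ from $z_i'$. Let $w_i$ be a state adjacent to $h_j$ on a geodesic from $z_i$ to $z_i'$. Each of $z_i,z_i'$ is separated from $w_i$ by $\ell$ consecutive hyperplanes of $\gamma_i$.

A hyperplane $h$ separating $w_i$ from $C_i$ has $z_i$ or $z_i'$ on the same side as $w_i$. So $h$ crosses $\ell$ consecutive hyperplanes of $\gamma_i$, and its label lies in the support of $F_i^\perp$. Thus $w_i\in C_i\times F_i^\perp$, and $d(z,I\times E^\perp)\le d(z,z')$. This proves local constancy. The last assertion holds because $\pi_I$ is injective on a parallel interval.
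\end{proof}

\begin{lemma}\label{lem:separate}
Let $F_i$ and $G_i$ be copies of factors. If $\lim G_i$ contains a non-empty open subset of $\lim F_i$, then $F_i\le G_i$ for almost all $i$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:full}(1), there are $\eta>0$ and $\ell$-full geodesics in $F_i$ of length at least $\eta s_i$ whose endpoints are at distance $o(s_i)$ from $G_i$. All but $o(s_i)$ of their hyperplanes cross $G_i$. So the gate of $G_i$ in $F_i$ carries every label of $F_i$, and it equals $F_i$ by Lemma~\ref{lem:gate}.
\end{proof}

\subsection{Linked planes}
\begin{definition}
A bilipschitz image $Q$ of $\mathbb{R}^2$ in a cone $M$ is a \emph{linked plane} if, for every $p\in Q$, no loop in $Q\setminus\{p\}$ with non-zero winding number about $p$ is null-homotopic in $M\setminus\{p\}$.
\end{definition}

Bilipschitz homeomorphisms between cones preserve linked planes.

\begin{lemma}\label{lem:linked}
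If $\alpha$ and $\beta$ are geodesic lines in full trees of $E$ and $E^\perp$, then $\alpha\times\beta$ is a linked plane.
\end{lemma}
\begin{proof}
The map $\pi=(\pi_\alpha,\pi_\beta)$ retracts $M$ onto $\alpha\times\beta$. Suppose that a loop winding about $p$ bounds a singular disk with image $\Delta\subset M\setminus\{p\}$. Then $\pi(\Delta)$ contains a neighborhood of $p$ in the plane. Choose $z_j\in\Delta$ such that $\pi(z_j)\to p$ and both coordinates of $\pi(z_j)$ differ from those of $p$. Let $z\in\Delta$ be an accumulation point. Neither $\pi_\alpha$ nor $\pi_\beta$ is locally constant at $z$. By Lemma~\ref{lem:constant}, $z$ lies in $(\alpha\times E^\perp)\cap(E\times\beta)=\alpha\times\beta$. Hence $z=\pi(z)=p$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:squares}
Let $Q,Q_1,\dots,Q_k$ be linked planes in $M'$.
\begin{enumerate}
\item If $I\times J\subset Q$ is a square with corner $p$, then no non-degenerate interval $[p,z]$ spans a rectangle with both $I$ and $J$.
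\item Every square in $Q$ is convex, and so are its sides.
\item If $p\in\bigcap_jQ_j$, there is a finite complex of squares in $M'$, with $p$ as a vertex, such that each $Q_j$ agrees near $p$ with a union of closed $2$-cells.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Otherwise, by (M1), we could push $\partial(I\times J)$ along a geodesic from $p$ to $z$ and contract it there, avoiding the center of the square.

(2) Let $I\times J$ be the square and $a,b$ the ends of $I$. If $[a,b]\ne I$, some geodesic $I'$ from $a$ to $b$ misses an interior point $w$ of $I$. Since $[a,b]$ is contractible, $\partial(I\times J)$ is homotopic to $\partial(I'\times J)$ in $([a,b]\times\partial J)\cup(\{a,b\}\times J)$. The latter loop bounds $I'\times J$. All this avoids $(w,t)$ for an interior point $t$ of $J$, a contradiction. So $I$ is convex, and the same holds for $J$.

(3) Choose a Jordan curve $c_j\subset Q_j\setminus B(p,3)$ surrounding $Q_j\cap B(p,3)$. Apply (M4) to closely spaced points on all the $c_j$. Using $\CAT(0)$ geodesics, we see that $c_j$ is homotopic outside $B(p,2)$ to an edge loop of $\Upsilon$. This loop is null-homotopic in the $2$-skeleton $\Upsilon^{(2)}$. Since $Q_j$ is linked, $Q_j\cap B(p,2)\subset\Upsilon^{(2)}$.

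Subdivide $\Upsilon^{(2)}$ into small squares so that $p$ is a vertex. An open $2$-cell in $B(p,1)$ meets $Q_j$ in a closed subset, which is also open by invariance of domain. So it is contained in $Q_j$ or disjoint from it. The $1$-skeleton contains no open subset of $Q_j$, and (3) follows.
\end{proof}

\subsection{Images of limit regions}
In this subsection, $g:M\to M'$ is a bilipschitz homeomorphism and $E\times E^\perp\subset M$ is a limit region.

\begin{proposition}\label{prop:rectangles}
Let $x,x'\in E$ and $y,y'\in E^\perp$. For all full trees $T\subset E$ and $S\subset E^\perp$, the sets $g(T\times\{y\})$ and $g(\{x\}\times S)$ are convex. Moreover, $g(x,y)$, $g(x',y)$, $g(x',y')$, $g(x,y')$ form a rectangle.
\end{proposition}
\begin{proof}
\textbf{Step 1: local structure.}
Let $\alpha\subset T$ and $\beta\subset S$ be geodesic lines and put $Q=g(\alpha\times\beta)$. The sets $g(\alpha\times\{s\})$ and $g(\{t\}\times\beta)$ form two families of \emph{leaves} in $Q$. Extend $\beta$ to a tripod of rays centered at $s$. The three lines of this tripod give three linked planes whose intersection is $g(\alpha\times\{s\})$. By Lemma~\ref{lem:squares}(2) and (3), near each of its points this leaf is a union of two convex arcs issuing from that point. The same holds for the other family.

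Let $\Sigma\subset Q$ be a square. It is a convex product of two arcs, so the only convex arcs in it are horizontal or vertical. At an interior point, the four half-leaves therefore take the four coordinate directions. The two leaves cross, so both are straight there. Hence each horizontal or vertical segment across the interior of $\Sigma$ lies in a leaf. A horizontal segment and a vertical one meet, so they belong to different families. By continuity, $\Sigma$ is the image of a product of arcs in $\alpha\times\beta$, and its sides lie in leaves.

By Lemma~\ref{lem:squares}(3), it follows that at each $p\in Q$, any two half-leaves of different families have initial arcs which are the sides of a square in $Q$.

\textbf{Step 2: convexity.}
By Step~1 and Lemma~\ref{lem:squares}(1), initial arcs of the two halves of one leaf at $p$ never span a rectangle. A compact piece of a leaf is a finite concatenation of convex arcs, so it is convex by (M3) and induction. Every $y\in E^\perp$ lies on a line in some full tree. Hence $g(T\times\{y\})$ is convex, and similarly so is $g(\{x\}\times S)$.

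\textbf{Step 3: parallel trees.}
Put $C=g(T\times\{y\})$ and $C'=g(T\times\{y'\})$. These sets are at finite Hausdorff distance. By (M2), $\pi_C(C')$ is a coarsely dense subtree of $C$. So it contains every line and equals $C$. By symmetry, $\pi_{C'}:C\to C'$ is a surjective isometry. Through $g$ it defines a homeomorphism of $T$ of bounded displacement. Such a homeomorphism preserves every line, so it fixes the center of every tripod of rays, and is the identity. By (M2), the last assertion of the proposition holds when $x,x'$ lie in one full tree. Symmetrically, it holds when $y,y'$ do.

\textbf{Step 4: general rectangles.}
Put $p=g(x,y)$, $q=g(x',y)$ and $r=g(x,y')$. Choose lines $\alpha\ni x$ and $\beta\ni y$ in full trees, and a square $I\times J\subset g(\alpha\times\beta)$ with corner $p$, where $I\subset g(\alpha\times\{y\})$. By Step~3, $I$ spans a rectangle with $[p,r]$, and $J$ spans one with $[p,q]$. So $[p,\mu(p,q,r)]$ spans a rectangle with both. Lemma~\ref{lem:squares}(1) gives $\mu(p,q,r)=p$, that is, $p\in[q,r]$. The same argument applies at the other three corners.
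\end{proof}

\begin{proposition}\label{prop:limit}
For each $(x,y)\in E\times E^\perp$, the map $g$ takes the horizontal and vertical slices through $(x,y)$ onto the horizontal and vertical slices through $p=g(x,y)$ of a limit region in $M'$.
\end{proposition}
\begin{proof}
Choose compact non-degenerate tripods $\tau\ni x$ and $\tau'$ in full trees of $E$ and $E^\perp$, where $\tau'$ has ends $y=y_1,y_2,y_3$. By Proposition~\ref{prop:rectangles}, the sets $g(\tau\times\{y_k\})$ are convex tripods, and the projections between them preserve the $\tau$-coordinate. Each is the limit of convex hulls $H_k^i$ of three states of $X'$.

Let $C^i\subset H^i_1$ be the gate of $H_3^i$ in the gate of $H_2^i$ in $H_1^i$. Its limit is $g(\tau\times\{y_1\})$. It has a parallel copy in $H^i_k$, with limit $g(\tau\times\{y_k\})$. Thus, in the limit of the parallel sets $C^i\times(C^i)^\perp$, the tripod $g(\tau\times\{y\})$ is horizontal. The tripod $g(\{x\}\times\tau')$ is the convex hull of its ends, so it is vertical.

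Decompose $C^i$ and $(C^i)^\perp$ into pieces with connected label sets by Lemma~\ref{lem:labels}. A convex tripod in a product varies in only one coordinate. Apply Lemma~\ref{lem:enlarge} to the two pieces in which our tripods vary. We obtain a limit $E'\times E'^\perp$ of regions through $p$ in which $g(\tau\times\{y\})$ is horizontal and $g(\{x\}\times\tau')$ is vertical. Since $E'$ and $E'^\perp$ contain tripods, this is a limit region.

Let $z$ lie in its horizontal slice through $p$. By Proposition~\ref{prop:rectangles} for $g^{-1}$, the interval from $(x,y)$ to $g^{-1}(z)$ spans a rectangle with $\{x\}\times[y,y_2]$. Lemma~\ref{lem:constant} gives $g^{-1}(z)\in E\times\{y\}$. The vertical slice is treated in the same way. Hence $g^{-1}$ takes the two slices of $E'\times E'^\perp$ through $p$ into those of $E\times E^\perp$.

Repeating the argument for $g^{-1}$ gives a limit region $E''\times E''^\perp$ whose slices through $(x,y)$ are taken by $g$ into those of $E'\times E'^\perp$. They are therefore contained in those of $E\times E^\perp$. By Lemma~\ref{lem:separate}, the corresponding factors satisfy $F_i''\le F_i$ and $F_i''^\perp\le F_i^\perp$ for almost all $i$. So their supports agree, and $F_i''=F_i$ by Lemma~\ref{lem:order}. All the above inclusions of slices are thus equalities.
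\end{proof}

\subsection{Proof of Theorem~\ref{thm:poset}}
Let $F$ be big and $x\in R(F)$. Call a big factor $F'$ of $X'$ a \emph{$\delta$-model} for $F$ at $(x,r)$ if, for some $x'\in R(F')$ with $d(f(x),x')\le\delta r$, each of the sets $f(F(x))$ and $F'(x')$ meets $B(f(x),r)$ inside the $\delta r$-neighborhood of the other. We claim the following, with constants independent of $F$, $x$ and the $(\lambda,\varepsilon)$-quasi-isometry $f$.
\begin{enumerate}
\item[(a)] For each $\delta>0$, there are $\delta$-models at $(x,r)$ for all sufficiently large $r$.
\item[(b)] For some $\delta>0$ and all sufficiently large $r$, any $\delta$-models at $(x,r)$ and $(y,r')$ coincide if $d(x,y)\le1$ and $r\le r'\le2r$.
\end{enumerate}
Counterexamples to (a) with $r_i\to\infty$ would contradict Proposition~\ref{prop:limit} in the cones based at $x_i$ and $f_i(x_i)$ with scale $r_i$. Counterexamples to (b) with $\delta_i\to0$ and $r_i\to\infty$ would give distinct factors whose limits contain the base point and agree in the open unit ball. This contradicts Lemma~\ref{lem:separate}.

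Fix $\delta$ as in (b), and $r_0$ such that (a) and (b) hold for $r\ge r_0$. Since $R(F)$ is connected, the model is independent of $x$ and of $r\ge r_0$. We call it $f_*F$. Then $f(R(F))$ lies within $D_0=\delta r_0$ of $R(f_*F)$.

Now take cones with constant base points, and write $F_\omega$ for the limit of a fixed factor $F$. Almost all the factors given by Proposition~\ref{prop:limit} are $\delta$-models for $F$, and their complements are $\delta$-models for $F^\perp$. Hence
\[
f_\omega(F_\omega)=(f_*F)_\omega\quad\text{and}\quad f_*(F^\perp)=(f_*F)^\perp .
\]
By (M2), $F_\omega\cap G_\omega$ is the limit of the gate of $G$ in $F$. By Lemmas~\ref{lem:gate} and~\ref{lem:full}, it is homeomorphic to $\mathbb{R}$ exactly when this gate is at finite Hausdorff distance from a line. So $f_\omega$ also takes the limit of each line in $\cF(X)$ to the limit of a line in $\cF(X')$. The same holds for a quasi-inverse of $f$. By Lemma~\ref{lem:separate}, $F\le G$ if and only if $F_\omega\subset G_\omega$. Thus $f_*$ extends to an isomorphism of posets.\qed

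\section{Trees at a vertex}\label{sec:trees}

\subsection{Extensions and hexagons}
Fix $v\in V$, and let $\cE(v)$ be the set of edges at $v$. The hyperplanes with labels in $\{v\}\times[n]$ are pairwise disjoint. Let $\sT_v$ be the dual tree and $q_v:X\to\sT_v$ the projection. A vertex of $\sT_v$ is \emph{black} if $v$ is occupied in the states above it, and \emph{white} otherwise. Each edge of $\sT_v$ has a \emph{direction} in $\cE(v)$, namely the edge along which the particle moves. A black vertex has exactly one edge of each direction.

A \emph{$k$-tree} at $v$ is a complex $X_{\{v\}\times P}(x)$ with $(\{v\},P)$ admissible at $x$ and $|P|=k$. We identify it with its isomorphic image in $\sT_v$, which does not depend on the parallel copy. The $0$-trees are the white vertices and the $1$-trees are the stars of black vertices. For $k\ge2$ the $k$-trees are factors, and $\le$ is inclusion in $\sT_v$.

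Given a $k$-tree, put $Y=X_{(V\setminus\{v\})\times P^c}(x)$. For $e\in\cE(v)$, let $Y^e\subset Y$ be spanned by the states in which $e$ carries a particle of $P^c$. At such a state, adding to $P$ the particle of $P^c$ nearest to $v$ on $e$ gives a $(k+1)$-tree, which we call an \emph{extension in direction $e$}. These extensions correspond to the components of $Y^e$. Every $(k+1)$-tree containing the given $k$-tree is an extension. Two extensions in different directions are \emph{neighbors} if the corresponding components meet. Neighbors lie in a common $(k+2)$-tree.

\begin{lemma}\label{lem:connected}
If $k\le n-3$, then any two extensions of a $k$-tree are joined by a chain of neighbors.
\end{lemma}
\begin{proof}
In this proof, `particle' means a particle of $P^c$. For $A\ni v$, let $U_A$ be the induced subgraph of $Y^{(1)}$ on the states having a particle in $\Gamma[A]$. Each edge of $U_{\{v\}}$ lies in some $Y^e$, so it suffices to show that $U_{\{v\}}$ is connected. The graph $U_V=Y^{(1)}$ is connected. So let $u\notin A$ be adjacent to $A$ and assume that $U_{A\cup\{u\}}$ is connected. We show that $U_A$ is connected.

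For $y\in U_{A\cup\{u\}}\setminus U_A$, an \emph{exit} of $y$ is a state of $U_A$ reached from $y$ by moves with a single label $(u,i)$. Exits exist, since $u$ is adjacent to $A$.

We claim that any two exits $y_1,y_2$ of $y$ lie in one component of $U_A$. Let $i,j$ be the particles they use, possibly equal. At $y$, each of these is on $u$ or nearest to $u$ on its edge, and no other particle is on $u$. There is a further particle, since $|P^c|\ge3$. Join it to $\Gamma[A]$ by an arc in the connected space $\Gamma\setminus\{u\}$, avoiding $i$ and $j$. The last particle on this arc can be moved along it into $\Gamma[A]$. These moves have labels independent of $\{u\}\times\{i,j\}$. Starting at $y_1$, perform them, then perform the moves from $y_1$ to $y_2$, and then undo them. This path stays in $U_A$, proving the claim.

Assign to each $y\in U_{A\cup\{u\}}$ the component $c(y)$ of $U_A$ which contains $y$ or its exits. It remains to check that $c(y)=c(y')$ when $y,y'$ differ by a move at a vertex $w$ and are not both in $U_A$.

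If $w=u$, then one is an exit of the other or they have a common exit. If $w\ne u$, let $y'$ be the state in which $w$ is occupied. Then $y'\notin U_A$. The moves leading to an exit of $y'$ do not use the particle on $w$. So they can be performed from $y$, and lead to a state $y_1\in U_A$ adjacent to that exit. If $y\notin U_A$, then $y_1$ is an exit of $y$. If $y\in U_A$, then the whole path from $y$ to $y_1$ lies in $U_A$.
\end{proof}

\begin{corollary}\label{cor:connected}
Any two $2$-trees at $v$ are joined by a chain in which consecutive ones lie in a common $3$-tree.
\end{corollary}
\begin{proof}
For $2$-trees sharing a black vertex, this is the case $k=1$ of Lemma~\ref{lem:connected}. By the case $k=0$, any two black vertices of $\sT_v$ are joined by a chain in which consecutive ones lie in a common $2$-tree.
\end{proof}

We record the shape of $2$-trees and $3$-trees. Put $d=|\cE(v)|\ge3$.
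\begin{enumerate}
\item[(T1)] The \emph{color} of a black vertex $p$ in a $2$-tree $L$ is the edge $a\in\cE(v)$ carrying the second particle. The edge of direction $a$ at $p$ ends in a leaf of $L$. The edge of direction $b\ne a$ leads, through a bivalent white vertex, to a black vertex of color $b$. So the black vertices form a $(d-1)$-regular tree $L^\bullet$, in which each vertex has one neighbor of every other color.
\item[(T2)] Let $Z$ be an extension of $L$ in direction $c$. If $p\in L^\bullet$ has color $a\ne c$, then it lies in exactly one other $2$-tree $L'\subset Z$. Its color in $L'$ is $c$, and $Z$ extends $L'$ in direction $a$. If $p$ has color $c$, it lies in no other $2$-tree of $Z$.
\item[(T3)] If two distinct $2$-trees in $Z$ meet, they have exactly one particle in common, and by Lemma~\ref{lem:labels} their intersection is a $1$-tree. If three distinct ones meet pairwise, they share a vertex by the Helly property. This vertex is white, the three particles lie on distinct edges there, and its three neighbors in $Z$ are the black vertices of the pairwise intersections.
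\end{enumerate}

The \emph{height} of $F\in\cF(X)$ is the largest length of a chain descending from $F$. A \emph{hexagon} consists of six distinct elements, $L_1,L_2,L_3$ of height $0$ and $Z_1,Z_2,Z_3$ of height $1$, with $L_j<Z_k$ whenever $j\ne k$.

\begin{lemma}\label{lem:height}
Let $F$ be a factor of type $(A,k)$.
\begin{enumerate}
\item If $A^c$ is connected, and either $k\le n-3$, or $k=n-2$ and $|A^c|\ge2$, then $F\in\cF(X)$.
\item If $F\in\cF(X)$, then its height is at most $|A|+k-3$, with equality if $k\ge2$.
\end{enumerate}
In particular, $2$-trees and $3$-trees belong to $\cF(X)$ and have heights $0$ and $1$. If $|V|\ge3$, then $4$-trees belong to $\cF(X)$ and have height $2$.
\end{lemma}
\begin{proof}
(1) By Lemma~\ref{lem:full}(3), $F^\perp$ is a factor which is not a line. So $F$ is big unless it is a line, in which case $k\le2$. There are at least two edges between $A$ and $A^c$. Put one particle of $P_F^c$ on each of two such edges. Adding either particle to $P_F$ gives a big factor, and these two factors intersect in $F$.

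(2) The number $|A|+k$ is at least $3$ and increases strictly along chains, by Lemma~\ref{lem:order}. This gives the upper bound. For the lower bound we use the following.

\begin{observation}
If $A\ne V$ is connected and $|A|\ge2$, then some $a\in A$ has a neighbor in $A^c$ and leaves $A\setminus\{a\}$ connected.
\end{observation}
This is clear if the subgraph induced by $A$ has no cut vertex. Otherwise, take an end block of it, with cut vertex $c$. Since $\Gamma\setminus\{c\}$ is connected, another vertex of this block has a neighbor in $A^c$.

Let $k\ge2$. Then $A^c$ is connected and $k\le n-1$, and $|A^c|\ge2$ if $k=n-1$. Discard particles one at a time, by parking them on an edge leaving $A$, until two remain. Then discard vertices one at a time by the observation. By (1), the resulting chain lies in $\cF(X)$.
\end{proof}

\begin{lemma}\label{lem:hexagon}
Consider trees at $v$.
\begin{enumerate}
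\item In a hexagon of $2$-trees and $3$-trees, the three $2$-trees share a black vertex.
\item Let $Z,Z'$ be neighboring extensions of a $2$-tree $L$, and let $p\in L^\bullet$ have a color different from both directions. Then $L,Z,Z'$ and the other $2$-trees through $p$ in $Z$ and $Z'$ belong to a hexagon contained in a $4$-tree.
\item Two distinct $2$-trees in a $3$-tree $Z$ meet if and only if they belong, with $Z$, to a hexagon of trees at $v$. The hexagon can then be chosen in a $4$-tree.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Lemma~\ref{lem:gate}, the gate of $Z_2$ in $Z_1$ is $X_{\{v\}\times P}(x)$ with $P_{L_3}\subset P\subsetneq P_{Z_1}$. So $Z_1\cap Z_2=L_3$ in $\sT_v$, and likewise for the other pairs. By the Helly property, $Z_1\cap Z_2\cap Z_3$ is non-empty. It equals each $L_j\cap L_k$, $j\ne k$, which is a $1$-tree by (T3).

(2) Up to renaming, there is a state above $p$ with particle $1$ on $v$ and particles $2,3,4$ nearest to $v$ on three distinct edges, at which $L,Z,Z'$ have particle sets $\{1,2\},\{1,2,3\},\{1,2,4\}$. The subsets of $\{1,2,3,4\}$ which contain $1$ and have two or three elements give the hexagon.

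(3) One direction is (1). Conversely, let $L,L'\subset Z$ share $p$, with colors $a,b$. Moving in $Z^\perp$, bring a fourth particle to a third edge at $v$. This gives a neighbor $Z'$ of $Z$ over $L$, to which (2) applies.
\end{proof}

\subsection{Recognizing trees in the poset}
A factor is \emph{solitary} if it has only one particle. By Lemma~\ref{lem:height}, an element of height $2$ is solitary, or a $4$-tree, or of type $(\{u,v\},3)$ or $(\{u,v,w\},2)$. Call an element $G$ of height $2$ \emph{thick} if, for some $L<G$, at least three elements of $\cF(X)$ lie strictly between $L$ and $G$.

If $L\le G$, then Lemma~\ref{lem:labels} gives
\[
R(L)\cap R(G)=L\times W\times G^\perp,\qquad W=X_{(A_G\setminus A_L)\times(P_G\setminus P_L)}(x).
\]
If $L\le Z\le G$, then $R(Z)$ meets this set by the Helly property. Moves in $L$ and $G^\perp$ preserve $R(Z)$, so $R(Z)$ meets $W$. Hence:
\begin{itemize}
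\item[$(*)$] The number of factors between $L$ and $G$ with a given support is at most the number of states of $W$ at which that support is admissible.
\end{itemize}
If $A_L=A_G$ or $P_L=P_G$, then $W$ is a point. In that case a copy of $G$ contains exactly one copy of $L$, and we regard $L$ as a subcomplex of $G$.

\begin{lemma}\label{lem:thick}
Let $G\in\cF(X)$.
\begin{enumerate}
\item If $G$ is a $4$-tree, then it is not thick and it lies above a hexagon.
\item If $G$ has type $(\{u,v\},3)$, then it is thick.
\item If $G$ has type $(\{u,v,w\},2)$ and lies above a hexagon, then it is thick.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) This follows from $(*)$ and the construction in Lemma~\ref{lem:hexagon}(2).

(2) Put two particles of $G$ on an edge at $v$, defining a $2$-tree $L<G$, and put the third particle $i$ on $u$. Move $i$ onto an edge $e$ at $u$. If $e$ ends at $v$, we get a $3$-tree between $L$ and $G$. Otherwise we get a factor of type $(\{u,v\},2)$ between them. These belong to $\cF(X)$ by Lemma~\ref{lem:height}. No hyperplane with label $(u,i)$ crosses their regions, so different edges $e$ give different factors. There are at least three edges at $u$.

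(3) Let $A\times\{1,2\}$ be the support of $G$. Suppose first that no $L_j$ in the hexagon is solitary. Then all six elements are subcomplexes of $G$ with particle set $\{1,2\}$. Each $L_j$ has one vertex of $A$ and each $Z_j$ has two. The $Z_j$ meet pairwise, so they share a state $y$. Being distinct, they have distinct supports. By Lemma~\ref{lem:labels}, their pairwise intersections are the $L_j$. So the $L_j$ are trees at $u$, $v$ and $w$, all containing $y$. At $y$, particle $1$ then lies on an edge incident to all three vertices, which is absurd.

So we may assume that $L=L_1$ has support $\{u,v\}\times\{1\}$. In particular, $u$ and $v$ are joined by at least two edges. Both $Z_2$ and $Z_3$ lie between $L$ and $G$. Their possible supports are
\[
S_1=\{u,v\}\times\{1,2\}\quad\text{and}\quad S_2=A\times\{1\}.
\]
Here $W=X_{\{(w,2)\}}(x)$ is a $1$-tree at $w$ if particle $2$ is on $w$ or on an edge at $w$, and is a point otherwise. In $W$, the support $S_1$ is admissible exactly when particle $2$ is on an edge meeting $\{u,v\}$. The support $S_2$ is admissible exactly when it is on an edge leaving $A$.

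Suppose that $w$ has no neighbor outside $A$. Then $V\setminus\{u,v\}$ is disconnected, so no element of $\cF(X)$ has support $S_1$. Also $S_2$ can be admissible only if $W$ is a point. This contradicts $(*)$. Suppose next that only one edge joins $w$ to $\{u,v\}$. Then no factor has support $S_2$, and $S_1$ is admissible at no more than one state of $W$. This again contradicts $(*)$.

Hence $V\setminus\{u,v\}$ is connected, and at least two edges join $w$ to $\{u,v\}$. By Lemma~\ref{lem:height}, the supports $\{u,v\}\times\{1\}$, $S_1$ and $S_2$ define elements of $\cF(X)$ wherever they are admissible. Put particle $1$ on $u$ and particle $2$ on $w$. As in (2), moving particle $2$ onto the edges at $w$ shows that $G$ is thick.
\end{proof}

\begin{proposition}\label{prop:recognize}
Let $f_*$ be as in Theorem~\ref{thm:poset}. There is a bijection $\sigma$ from the vertices of $\Gamma$ to those of $\Lambda$ such that, for $k=2,3$, the map $f_*$ takes the $k$-trees at $v$ bijectively to the $k$-trees at $\sigma(v)$.
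\end{proposition}
\begin{proof}
By Corollary~\ref{cor:connected} and symmetry, it suffices to show that $f_*$ takes $3$-trees to $3$-trees.

If $|V|\ge3$, apply the observation in the proof of Lemma~\ref{lem:height} to $V\setminus\{v\}$. It shows that each $v$ has a neighbor $u$ with $V\setminus\{u,v\}$ connected. So $\cF(X)$ has thick elements. If $|V|=2$, then every element is a tree at a vertex and none is thick. Hence if one of the graphs has two vertices, so does the other, and we conclude by comparing heights.

Assume now that both graphs have at least three vertices. By Lemma~\ref{lem:thick}, the image of a $4$-tree is a $4$-tree or is solitary. Every $3$-tree lies in a $4$-tree, so its image is a $3$-tree or is solitary. By Corollary~\ref{cor:connected}, if one $3$-tree at a vertex has solitary image, then all $2$-trees and $3$-trees at that vertex have solitary images, all with the same particle. Suppose that this happens at $v$.

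\textbf{Step 1.} We show that the image of each $3$-tree $Z$ at $v$ has exactly three vertices in its support. Choose $u$ as above and $G>Z$ of type $(\{u,v\},3)$. Then $G$ also lies above a $3$-tree at $u$. If $f_*G$ were solitary, all $3$-trees at $u$ and $v$ would have solitary images with the same particle. But there is a $3$-tree $Z'\le Z^\perp$ at $u$, and $f_*Z'\le(f_*Z)^\perp$ has no particle in common with $f_*Z$. So $f_*G$ has at least two particles. By Lemma~\ref{lem:height}(2), it has at most three vertices, while $f_*Z$ has at least three. This proves the claim. It follows that the image of each $2$-tree at $v$ has exactly two vertices.

\textbf{Step 2.} Let $L_1,L_2$ be distinct $2$-trees which meet in $Z$. We show that $f_*L_1$ and $f_*L_2$ share a state of $f_*Z$ in which their particle is on a vertex of $\Lambda$. By Lemma~\ref{lem:hexagon}(3), the trees $L_1,L_2$ and $Z=Z_3$ belong to a hexagon in a $4$-tree. The image of this $4$-tree is solitary, and the six images are subtrees of it. The three $f_*Z_j$ share a state $y$, so their vertex sets are distinct. By Lemma~\ref{lem:labels} and Step~1, their pairwise intersections are the $f_*L_j$. These contain $y$, so their vertex sets are three distinct pairs whose pairwise unions are distinct triples. Such pairs have the form $\{a,b_1\},\{a,b_2\},\{a,b_3\}$. At $y$ the particle is on a vertex or edge meeting all three pairs, so it is on $a$ or on an edge at $a$. Moving it onto $a$ gives the required state.

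\textbf{Step 3.} Placing the particles of $Z$ on three distinct edges gives three $2$-trees in $Z$ which meet pairwise. In each of their images, take the subtree on which the particle lies in the subgraph induced by the two vertices of the support. By Step~2 these three subtrees of $f_*Z$ meet pairwise, so they share a state. The three images are distinct and meet, so their vertex sets are the three pairs in a triple. The subgraphs induced by these pairs have empty common intersection, a contradiction.
\end{proof}

\section{Quasi-isometric rigidity}\label{sec:rigidity}

\begin{theorem}\label{thm:rigidity}
Let $\Gamma,\Lambda$ be $2$-connected and $n,m\ge6$. For all $\lambda,\varepsilon$ there is $D$ such that, if $f:X_n(\Gamma)\to X_m(\Lambda)$ is a $(\lambda,\varepsilon)$-quasi-isometry, then $n=m$ and $f$ is within distance $D$ of a geometric isomorphism. No other geometric isomorphism is at bounded distance from $f$.
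\end{theorem}

We first rebuild the trees $\sT_v$ from $f_*$, and defer the proof of the theorem to Section~\ref{sec:proof}. Let $\sigma$ be as in Proposition~\ref{prop:recognize}.

\subsection{Recovering the dual trees}
\begin{proposition}\label{prop:trees}
For each $v\in V$ there are an isomorphism $\varphi_v:\sT_v\to\sT_{\sigma(v)}$ and a bijection $\sigma_v:\cE(v)\to\cE(\sigma(v))$ with the following properties. The map $\varphi_v$ preserves black vertices, takes edges of direction $e$ to edges of direction $\sigma_v(e)$, and takes each $2$-tree or $3$-tree $F$ at $v$ onto $f_*F$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:hexagon}(3), two $2$-trees in a $3$-tree meet if and only if their images do.

\textbf{Step 1: partial maps.}
Let $Z$ extend a $2$-tree $L$ in direction $c$, and let $c'$ be the direction in which $f_*Z$ extends $f_*L$. For $p\in L^\bullet$ of color different from $c$, let $L'\subset Z$ be the other $2$-tree through $p$. Define $\varphi_{L,Z}(p)$ to be the black vertex of $f_*L\cap f_*L'$.

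By (T2) and (T3), this is a bijection from the vertices of $L^\bullet$ not of color $c$ to the vertices of $(f_*L)^\bullet$ not of color $c'$. Two vertices in its domain are adjacent exactly when the corresponding trees $L'$ meet. So $\varphi_{L,Z}$ preserves adjacency. If $Z$ and $Z'$ are neighbors, then $\varphi_{L,Z}$ and $\varphi_{L,Z'}$ agree on their common domain. To see this, apply Lemma~\ref{lem:hexagon}(1) to the image of the hexagon in Lemma~\ref{lem:hexagon}(2).

\textbf{Step 2: the map on a $2$-tree.}
Take three pairwise neighboring extensions of $L$. Their directions are distinct, so any two vertices of $L^\bullet$ lie in the domain of one of the three partial maps. These maps therefore combine to an embedding of the regular tree $L^\bullet$ into $(f_*L)^\bullet$. By symmetry the two trees have the same valency, so the embedding is an isomorphism.

An isomorphism of $L^\bullet$ is determined by its values off one color, since each vertex of that color is the midpoint of two vertices of other colors. So two triples with a common extension give the same isomorphism. As $n-2\ge3$, every extension and every pair of neighbors belongs to such a triple. By Lemma~\ref{lem:connected}, a single isomorphism $\varphi_L:L^\bullet\to(f_*L)^\bullet$ extends all the $\varphi_{L,Z}$.

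In the notation of Step~1, $\varphi_L$ takes the vertices of color $c$ onto those of color $c'$. So $c\mapsto c'$ is a well-defined bijection $\sigma_L$. By (T1), $\varphi_L$ extends to an isomorphism $L\to f_*L$ which acts on directions by $\sigma_L$.

\textbf{Step 3: gluing.}
Let $L,L'\subset Z$ be distinct $2$-trees sharing a black vertex $p$, whose colors in them are $a$ and $b$. By construction $\varphi_L(p)=\varphi_{L'}(p)$. Let $a',b'$ be the colors of this vertex in $f_*L,f_*L'$. By (T2), both $\sigma_L$ and $\sigma_{L'}$ send $a$ to $a'$ and $b$ to $b'$. For $c\ne a,b$, the edge of direction $c$ at $p$ ends in the common vertex of $L$, $L'$ and a third $2$-tree $L''\subset Z$. By (T3), both $\varphi_L$ and $\varphi_{L'}$ send this vertex to the common vertex of $f_*L$, $f_*L'$ and $f_*L''$. Hence $\sigma_L=\sigma_{L'}$, and the two maps agree on the star of $p$.

By Lemma~\ref{lem:connected} with $k=1$, all $2$-trees through $p$ define the same map on the star of $p$ and the same bijection of directions. By the case $k=0$, the maps on two stars agree at a common white vertex and have the same bijection of directions. We obtain a map $\varphi_v:\sT_v\to\sT_{\sigma(v)}$ and a single bijection $\sigma_v$. The same construction for $f_*^{-1}$ gives the inverse. Finally, a $3$-tree is the union of the $2$-trees in it, so $\varphi_v(Z)=f_*Z$.
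\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigidity}}\label{sec:proof}
The projections $q_v$ embed $X$ isometrically into $\prod_v\sT_v$, and similarly for $X'$. Let $\Phi=\prod_v\varphi_v$.

\textbf{Step 1: $\Phi$ takes $X$ onto $X'$.}
Let $x$ be a state and let $u\ne v$. Every component of the space $\Gamma\setminus\{u,v\}$ contains an edge at $u$ and an edge at $v$. Using moves at other vertices, we can gather any prescribed number of its particles next to $v$ and the rest next to $u$. Since $n\ge6$, it follows that $q_v(x)\in Z$ and $q_u(x)\in Z'$ for some $3$-trees $Z$ at $v$ and $Z'$ at $u$ with $Z'\le Z^\perp$.

Then $f_*Z'\le(f_*Z)^\perp$, so $X'$ contains a product $f_*Z\times f_*Z'$. Hence the convex subcomplexes $q_{\sigma(v)}^{-1}(\varphi_vq_v(x))$, $v\in V$, meet pairwise. By the Helly property, $\Phi(x)\in X'$. By symmetry, $\Phi:X\to X'$ is an isomorphism of cube complexes.

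\textbf{Step 2: $\Phi$ is geometric.}
Let $e$ be an edge with ends $u,v$. Take a state in which $u,v$ are empty and $e$ carries exactly one particle. The moves from $e$ onto $u$ and onto $v$ do not span a square. Their images are moves onto the distinct vertices $\sigma(u),\sigma(v)$ which do not span a square. So they move the same particle, and $\sigma_u(e)=\sigma_v(e)$. Thus $\sigma$ and the $\sigma_v$ define a graph isomorphism $\sigma:\Gamma\to\Lambda$.

The vertex $v$ is occupied at $x$ exactly when $\sigma(v)$ is occupied at $\Phi(x)$. To count the particles on $e\in\cE(v)$, choose another edge $e'\in\cE(v)$, and first move the particle on $v$, if any, onto $e'$. The count is the number of times one can then move a particle from $e$ onto $v$ and on to $e'$. This description is preserved by $\Phi$. Hence $n=m$, and $\Phi$ lifts the isomorphism $UK_n(\Gamma)\to UK_n(\Lambda)$ induced by $\sigma$.

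\textbf{Step 3: $f$ is close to $\Phi$.}
Put $g=\Phi^{-1}f$ and fix $v\in V$. Every $3$-tree $Z$ is big and satisfies $\Phi(Z)=f_*Z$. By Theorem~\ref{thm:poset}, $g(R(Z))$ lies within $D_0$ of $R(Z)$.

Let $r$ be the diameter of $K_n(\Gamma)$ and let $x$ be a state. For each three-element set $P\subset[n]$, choose a $3$-tree $Z_P$ at $v$ with particle set $P$ and $d(x,R(Z_P))\le r$. Then $d(g(x),R(Z_P))\le\lambda r+\varepsilon+D_0$.

No hyperplane crosses all these regions. Indeed, one with label $(v,i)$ misses $R(Z_P)$ if $i\notin P$, and one with label $(u,i)$, $u\ne v$, misses it if $i\in P$. So each hyperplane separating $x$ from $g(x)$ separates one of them from some $R(Z_P)$. Therefore
\[
d(f(x),\Phi(x))=d(g(x),x)\le\binom n3\bigl((\lambda+1)r+\varepsilon+D_0\bigr).
\]

\textbf{Step 4: uniqueness.}
A geometric automorphism of bounded displacement fixes every factor, by Lemma~\ref{lem:separate}. So it acts on each $\sT_v$, preserving every $2$-tree. Each black vertex is the only black vertex common to some pair of $2$-trees, and hence is fixed. The automorphism is therefore trivial on each $\sT_v$, and so on $X$.\qed

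\section{Applications}\label{sec:applications}

\subsection{Automorphisms and commensurations}
\begin{theorem}\label{thm:aut}
Let $\Gamma$ be $2$-connected and $n\ge6$. Every isomorphism between finite index subgroups of $\EB_n(\Gamma)$ is conjugation by a unique element of $\EB_n(\Gamma)$. In particular, each finite index subgroup has finite outer automorphism group, and Main Theorem~\ref{main:aut} holds.
\end{theorem}
\begin{proof}
Theorem~\ref{thm:rigidity} gives $\QI(\B_n(\Gamma))\cong\EB_n(\Gamma)$. An isomorphism $\psi:H\to H'$ between finite index subgroups induces a coarsely $\psi$-equivariant quasi-isometry of $X$, which is close to some $\Phi\in\EB_n(\Gamma)$. For $h\in H$, the elements $\Phi h\Phi^{-1}$ and $\psi(h)$ are at bounded distance, so they are equal. An element centralizing $H$ has bounded displacement, so $\Phi$ is unique.

Thus $\Comm(H)\cong\EB_n(\Gamma)$, and $\Aut(H)$ is the normalizer of $H$. The subgroups $\B_n(\Gamma)$ and $\PB_n(\Gamma)$ are normal, with quotients $\Aut(\Gamma)$ and $\mathbb{S}_n\times\Aut(\Gamma)$.
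\end{proof}

\subsection{Graphs with cut points}
\begin{proposition}\label{prop:cut}
If $\Gamma$ has an essential vertex and a cut point, and $n\ge3$, then $\Out(\B_n(\Gamma))$ is infinite.
\end{proposition}
\begin{proof}
Suppose first that there is a pendant edge $e$ at an essential vertex $v$. Take the placement with one particle on $v$ and all the others on $e$. All moves available there are at $v$, so the corresponding edges of $UK_n(\Gamma)$ lie in no square. A move onto a half-edge other than $e$ lies on an embedded circuit, which goes around a loop at $v$ or exchanges two particles at $v$. So $\B_n(\Gamma)=G_0*\langle t\rangle$ with $t$ of infinite order. The torsion-free group $G_0$ is non-trivial, because $\B_n(\Gamma)$ surjects onto $\mathbb{S}_n$. For $1\ne g\in G_0$, the automorphism fixing $G_0$ and sending $t$ to $tg$ has infinite order in $\Out(\B_n(\Gamma))$.

Suppose now that $\Gamma$ has no leaves. Write $\Gamma=\Gamma_1\cup\Gamma_2$, where $\Gamma_1\cap\Gamma_2$ is an essential cut vertex $v$ and $\Gamma_1\setminus\{v\}$ is connected. Both $\Gamma_j$ contain cycles. Let $Y_1\subset UK_n(\Gamma)$ be the subcomplex where all particles lie in $\Gamma_1$, and $Y_2$ the subcomplex where some particle lies in $\Gamma_2$. These are connected and cover $UK_n(\Gamma)$. In their intersection, one particle is on $v$ and the others are in $\Gamma_1\setminus\{v\}$. The intersection is connected and locally convex. Choosing a base point in it, with particle $1$ on $v$, we obtain
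\[
\B_n(\Gamma)=G_1*_CG_2,\qquad G_j=\pi_1(Y_j),\quad C=\pi_1(Y_1\cap Y_2).
\]
The permutations induced by $C$ fix $1$. Each $G_j$ contains an element whose permutation does not: gather all particles on a cycle of $\Gamma_j$ and rotate them. So $C\ne G_j$, and each $G_j$ fixes a unique vertex of the Bass--Serre tree.

Let $z\in G_2$ carry particle $1$ around a loop in $\Gamma_2$ with homology class $\zeta\ne0$. It centralizes $C$. Let $\theta$ be the automorphism which is conjugation by $z$ on $G_1$ and the identity on $G_2$. Suppose that $\theta^k$ is conjugation by $g$. Then $g$ centralizes $G_2$ and $z^{-k}g$ centralizes $G_1$. By uniqueness of the fixed vertices, $g\in G_2$ and $z^{-k}g\in G_1$. Hence $g\in z^kC$.

Collapsing $\Gamma_1$ and recording the homology class of each strand gives a homomorphism $\B_n(\Gamma)\to H_1(\Gamma_2)^n\rtimes\mathbb{S}_n$. It sends $g^{n!}$ to $(n!\,k\zeta,0,\dots,0)$. This element must commute with the image of $G_2$, which moves the first coordinate. Hence $k=0$.
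\end{proof}

\begin{theorem}\label{thm:sharp}
Let $\Gamma$ have an essential vertex and let $n\ge6$. The following are equivalent.
\begin{enumerate}
\item $\Gamma$ is $2$-connected.
\item $\B_n(\Gamma)$ has finite index in $\QI(\B_n(\Gamma))$.
\item $\Out(\B_n(\Gamma))$ is finite.
\end{enumerate}
\end{theorem}
\begin{proof}
Theorem~\ref{thm:rigidity} gives (1)$\Rightarrow$(2), and Proposition~\ref{prop:cut} gives (3)$\Rightarrow$(1). An automorphism at bounded distance from the identity fixes a finite index subgroup pointwise. It is then trivial, since $\B_n(\Gamma)$ embeds into a RAAG \cite{CW04} and so has unique roots. Thus $\Aut(\B_n(\Gamma))$ embeds into $\QI(\B_n(\Gamma))$, with the inner automorphisms corresponding to left translations. This gives (2)$\Rightarrow$(3).
\end{proof}

\subsection{Groups quasi-isometric to graph braid groups}
\begin{theorem}\label{thm:groups}
Let $\Gamma$ be $2$-connected and $n\ge6$. Every finitely generated group $H$ quasi-isometric to $\B_n(\Gamma)$ maps to $\EB_n(\Gamma)$ with finite kernel and finite index image. If $H=\B_m(\Lambda)$ for a graph $\Lambda$ and $m\ge6$, then $m=n$ and $\Lambda$ is homeomorphic to $\Gamma$.
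\end{theorem}
\begin{proof}
Left multiplication in $H$ gives a proper cobounded quasi-action on $X_n(\Gamma)$ with uniform constants. By Theorem~\ref{thm:rigidity}, each $h\in H$ acts within a uniform distance of a unique $\rho(h)\in\EB_n(\Gamma)$. By uniqueness, $\rho$ is a homomorphism. By uniformity, the resulting action is proper and cobounded. So $\rho$ has finite kernel and finite index image.

If $H=\B_m(\Lambda)$, then $H$ is torsion-free, so $\rho$ is injective and $\Out(H)$ is finite by Theorem~\ref{thm:aut}. Since $H$ is not cyclic, $\Lambda$ has an essential vertex. By Proposition~\ref{prop:cut}, $\Lambda$ is $2$-connected, and Theorem~\ref{thm:rigidity} applies.
\end{proof}

\end{document}
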